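\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\cc}{\mathfrak{c}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dil}{dil}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Sub-Finsler geodesics and nilpotent groups\\ with no rational growth series.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
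\maketitle

\begin{abstract}
We prove that, for every sufficiently large odd $r$, the model filiform group $\Z^r\rtimes\Z$ has a transcendental growth series with respect to every finite generating set. This answers in the negative the question of Duchin and Shapiro whether each nilpotent group has rational growth for some generating set. The proof describes almost geodesic words in the Cayley graph by means of polyhedral sub-Finsler geodesics. A family of geodesics with one extra switch contributes to the growth function a term that lies strictly between two consecutive powers of the radius.
\end{abstract}

\section{Introduction}

Let $S$ be a finite symmetric generating set of a nilpotent group, $1\in S$. By Pansu's theorem \cite{Pansu}, the rescaled balls $S^n$ converge to a ball of a polyhedral sub-Finsler metric on a Carnot group. Lokutsievskiy and Zelikin \cite{LZ} found such a metric with chattering shortest paths, and asked what the geodesics of the corresponding Cayley graph look like. A classical reason for questions of this kind is counting: a good enough description of geodesics gives a formula for $|S^n|$ and shows that the growth series $\sum|S^n|z^n$ is rational.

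This has been achieved for all generating sets of virtually abelian groups by Benson \cite{Benson}, and of the Heisenberg group by Duchin and Shapiro \cite{DS}. Stoll \cite{Stoll} proved that the five-dimensional Heisenberg group has a transcendental growth series for its standard generators and a rational one for other generators. Duchin and Shapiro asked whether every nilpotent group has rational growth for at least one generating set. Stoll's method needs the transcendence of the volume of the limit ball, and this seems out of reach for an arbitrary polyhedral norm. Negative results valid for all generating sets of a nilpotent group are known for complete growth \cite{BB} and for conjugacy growth \cite{Van}. We know of none for ordinary growth.

The paper contains:
\begin{itemize}
\item two-generator nilpotent groups whose growth series is transcendental for every finite generating set (Theorem~\ref{thm:main});
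\item a two-term asymptotic formula for their growth functions, with a lower bound on the remainder (Theorem~\ref{thm:asym});
\item a description of the almost geodesic words ending near a typical point of the limit sphere, for an arbitrary generating set (Propositions~\ref{prop:structure} and~\ref{prop:realize}).
\end{itemize}

The mechanism is arithmetic. Suppose that a sub-Finsler geodesic has one more switch than the dimension requires. Its switching times can then be moved in one direction at a cost that is only quadratic. A word must switch at integer times, and it uses this freedom to reduce the rounding error. The rounding loss therefore tends to zero, but in high dimension it does so very slowly. Most of our work goes into showing that nothing else on the sphere can make up for this loss.

The comparison of words with polygonal paths goes back to \cite{Stoll2,BL,DS}. As in \cite{LZ}, we use one edge of the unit ball to certify that a path is globally shortest. The lemmas of \S\ref{sec:words} use classical devices of Wright \cite{Wright} and Mal'cev \cite{Malcev}.

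The results are stated in \S\ref{sec:group}. The limit metric is studied in \S\ref{sec:limit} and \S\ref{sec:generic}, and words in \S\S\ref{sec:words}--\ref{sec:longer}. The geodesics with an extra switch are constructed in \S\ref{sec:family}, and the count is made in \S\ref{sec:count}.

\section{The model filiform groups}\label{sec:group}

Let $\PP$ be the space of real polynomials of degree less than $r$. The functionals $\delta_x,\delta'_x,\delta''_x\in\PP^*$ send $f$ to $f(x),f'(x),f''(x)$. Let $T^x$ be the shift on $\PP^*$, so that $T^x\delta_y=\delta_{x+y}$. The model filiform Carnot group is
\[
G=\R\times\PP^*,\qquad (X,m)(X',m')=(X+X',\,m+T^Xm').
\]
Let $\LL\cong\Z[T]/(T-1)^r$ be the integer span of the $\delta_k$, $k\in\Z$. Then $\Gamma_r=\Z\times\LL\cong\Z^r\rtimes\Z$ is a two-generator lattice of nilpotency class $r$.

We also regard $G$ as the vector space $\R^{r+1}$ with coordinates $X$ and $m_j=m(x^j)$, and write $Y=m_0$. The Euclidean metric is scaled so that $\Gamma_r$ has covolume $1$. The cosets of $G'=\{X=Y=0\}$ are called \emph{slices}. The dilation $\dil_\lambda$ multiplies $X$ by $\lambda$, $m_j$ by $\lambda^{j+1}$, and volume by $\lambda^D$, where $D=1+r(r+1)/2$.

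\begin{theorem}\label{thm:main}
There is $r_0$ with the following property. If $r\ge r_0$ is odd and $S\ni1$ is any finite symmetric generating set of $\Gamma_r$, then $\sum|S^n|z^n$ has the unit circle as its natural boundary. In particular, this series is not rational, algebraic or D-finite.
\end{theorem}

\begin{theorem}\label{thm:asym}
For the same $r$ and $S$ there are an integer $M\ge1$ and real numbers $A_0>0$, $A_1$, $c>0$ such that, for large $n$ divisible by $M$,
\[
|S^n|=A_0n^D+A_1n^{D-1}-R(n),\qquad c\,n^{D-1-48/r}\le R(n)=o(n^{D-1}).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the series is rational. Its coefficients are integers of polynomial growth, so by the theorems of Fatou and Kronecker its poles are roots of unity. Hence $R(n)$ is a polynomial on the large multiples of some integer. For $r>48$ its degree would lie strictly between $D-2$ and $D-1$, which is absurd. By the P\'olya--Carlson theorem \cite{Carlson}, an irrational series with integer coefficients and radius of convergence $1$ has the unit circle as its natural boundary.
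\end{proof}

From now on $r$ is large and $S$ is fixed. The constants $C,c>0$, and those in $O(\cdot)$, may depend on $r$ and $S$. An \emph{absolute} constant depends on neither. We will use a small parameter $\rho$, and write $A\lesssim B$ or $A=\tO(B)$ if $|A|\le C\rho^{-K}B$ with $K$ absolute. It is essential that these exponents do not depend on $r$.

\section{Shortest paths of the limit metric}\label{sec:limit}

For $s\in S$ put $\bar s=(X(s),Y(s))$. The polygon $\Omega=\operatorname{conv}\{\bar s\}$ is the unit ball of a norm on the plane. A \emph{path} is a polygonal path $\gamma=(x,y)$ starting at the origin. Its \emph{range} $[a,b]$ is its projection to the $x$-axis. Its endpoint in $G$ is
\[
\End(\gamma)=\Big(X,\int_\gamma\delta_x\,dy\Big),
\]
where $X$ is the final abscissa. Let $d(\xi)$ be the infimum of the lengths of paths with endpoint $\xi$. This is the sub-Finsler distance from the identity; it is continuous and homogeneous under dilations. Put $\BB=\{d\le1\}$ and $\Sigma=\{d=1\}$. The automorphism of $\Gamma_r$ induced by $x\mapsto-x$ exchanges the half-spaces $X>0$ and $X<0$. Since $S$ is arbitrary, we treat only $X\ge0$.

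A word $w=s_1\dots s_n$ defines the point $\xi_w=\dil_{1/n}w$. It also defines a path $\gamma_w$ on $[0,1]$, with velocity $\bar s_j$ on $[\frac{j-1}n,\frac jn]$. With $z_s=m_1(s)-\frac12X(s)Y(s)$, Taylor's formula gives
\begin{equation}\label{eq:boost}
\xi_w=\End(\gamma_w)+n^{-2}\sum_jz_{s_j}\delta'_{x(j/n)}+O(n^{-2}).
\end{equation}

A path is \emph{standard} if it consists of three \emph{passes}, $0\to a$, $a\to b$ and $b\to X$, on each of which $x$ is monotone. It \emph{turns} at $a$ if $a<0$, and at $b$ if $b>X$.

\begin{lemma}\label{lem:standard}
For fixed $a,b,X$, the set of pairs $(L,m)$ such that $(X,m)$ is the endpoint of a path with range $[a,b]$ and length at most $L$ is convex. Each such pair is realized by a standard path with at most $C$ sides. In particular, shortest paths exist and $d$ is semialgebraic.
\end{lemma}

\begin{proof}
Given a path, fix one visit to $a$ and one to $b$. Assign to the first pass the part in $x<0$ before the visit to $a$. Assign to the third pass the part in $x>X$ after the visit to $b$, and to the second pass the rest. Push $dy$ on each part forward to the $x$-axis. The three measures $\nu_i$ define a standard path with the same endpoint. Its length is $\sum_i\int\|(\pm dx,d\nu_i)\|$, and by the triangle inequality this is at most the original length. The length is convex in $(\nu_i)$ and the endpoint is affine, which proves the first claim.

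On each pass, write $\nu_i$ as a sum of two parts. The first has a density that is a convex combination, with weights $\theta(x)$, of slopes of vertices of $\Omega$. The second is a vertical remainder, whose cost is proportional to its total variation. By Carath\'eodory's theorem the remainder can be replaced by boundedly many atoms. The vectors (cost, moments) of all measurable $\theta$ form a convex set. Any linear functional on it is maximized by a $\theta$ with boundedly many steps, because finitely many polynomials of degree less than $r$ are being compared pointwise. Such $\theta$ form a compact family. A second application of Carath\'eodory's theorem finishes the proof.
\end{proof}

Put $h=\|(0,1)\|$ and write the polar polygon as
\[
\Omega^\circ=\{(u,v):|v|\le h,\ u_-(v)\le u\le u_+(v)\}.
\]
The ordinates of its vertices are called \emph{levels}; they are rational. The width $\omega=u_+-u_-$ is even and concave. We have $\omega(h)>0$ exactly when $\Omega$ has a vertical vertex.

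Inserting a short segment with velocity $e$ at time $\tau$ moves the endpoint at the rate
\[
V(e,\tau)=\Big(e_x,\ e_y\delta_{x(\tau)}+e_x\int_\tau^{\rm end}\delta'_x\,dy\Big).
\]
For a covector $p=(p_0,P)\in\R\times\PP$ we have $p\cdot V(e,\tau)=\langle\pi(\tau),e\rangle$, where
\[
\pi(\tau)=\Big(p_0+\int_\tau^{\rm end}P'(x)\,dy,\ P(x(\tau))\Big)
\]
is the \emph{momentum}. A standard path, together with $p$, is an \emph{extremal} if $\pi\in\Omega^\circ$ and $\langle\pi,\dot\gamma\rangle=\|\dot\gamma\|$. Suppose that $d$ is differentiable at the endpoint of a shortest standard path. Inserting and deleting short segments shows that the path is an extremal with $p=\nabla d$. This is the Pontryagin maximum principle.

A path is \emph{flat} if all its directions lie on one edge of $\Omega$. The endpoints of flat paths form the set $\mathcal F=\{d=\|(X,Y)\|\}$. The momentum of a non-flat extremal visits at least two vertices of $\Omega^\circ$, so $P$ is not constant. For non-constant $P$ and $X>0$, extremality amounts to three conditions.
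\begin{enumerate}
\item[(E1)] $|P|\le h$ on the range. The slope is $-u_+'(P)$ on rightward sides and $-u_-'(P)$ on leftward sides.
\item[(E2)] Upward vertical sides occur only where $P=h$, and downward ones only where $P=-h$.
\item[(E3)] At a turn, $|P|=h$ and $H|P'|=\omega(h)$, where $H\ge0$ is the height of the vertical side there. An initial or final vertical side satisfies $H|P'|\le\omega(h)$.
\end{enumerate}

Suppose that $|P|\le h$ on the range of a path which visits $a$ before $b$. Then
\begin{equation}\label{eq:calib}
\text{length}-m(P)-U(a,b)=\int\big(\|\dot\gamma\|-u_\pm(P)\dot x-P\dot y\big)\,d\tau\ge0,
\end{equation}
where the sign is $+$ between the two visits and $-$ otherwise, and
\[
U(a,b)=\int_0^Xu_+(P)\,dx+\int_{[a,0]\cup[X,b]}\omega(P)\,dx .
\]
Equality holds for extremals. If the path visits $b$ first, the left side is at least $\int_0^X\omega(P)\,dx$.

Let a non-flat extremal have sides with unit directions $e_1,\dots,e_k$ and lengths $\ell=(\ell_1,\dots,\ell_k)$. Each $e_i$ is vertical or a vertex of $\Omega$, and $k\le C$. Let $F$ be the polynomial map that sends side lengths to the endpoint. The symbols $dF$ and $d^2F$ denote its derivatives at $\ell$. The $i$-th column of $dF$ is $V(e_i,\tau)$, for any $\tau$ on the $i$-th side. Hence $p\cdot dF(t)=\sum t_i$.

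\section{Nondegenerate extremals}\label{sec:generic}

We use two standard facts \cite{YC} about semialgebraic sets and maps of bounded complexity in a bounded region. Area means $r$-dimensional measure in $\R^{r+1}$.
\begin{enumerate}
\item[(S1)] A set of dimension at most $r$ in a ball of radius $\delta$ has area $O(\delta^r)$. For $\tau\le\delta$, its $\tau$-neighborhood has volume $O(\tau\cdot\text{area}+\tau^2\delta^{r-1})$.
\item[(S2)] (Quantitative Sard theorem.) Let $F$ be a polynomial map to $\R^{r+1}$. Its values at the points where $\|p'\circ dF\|<\rho\|p'\|$ for some covector $p'$ have volume $O(\rho)$.
\end{enumerate}

Consider a non-flat extremal of length at most $2$ with $X>0$. We move all vertical sides interior to the range onto the middle pass; this changes neither the length nor the endpoint. Put $C_0=2\max_\Omega|x|$. Let $J=[\alpha,\beta]$ be the component of
\[
\{x:\ |P(x)|\le h,\ |x|\le C_0\cdot\text{length}\}
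\]
that contains the range, and put $\lambda=\beta-\alpha$. A \emph{root} is a zero of $P-v$ in $[-2\lambda,2\lambda]$, where $v$ is a level. A \emph{tangency} is a multiple root that carries a vertical side.

Let $c_1<\dots<c_j$ be the tangencies, $\Pi=\prod(x-c_l)$ and $q=r-2-j$. We call $P$ \emph{exceptional} if $q=0$, or if $q=1$ and $P'/\Pi$ has a zero in $(\alpha,\beta)$.

\begin{definition}
The extremal is \emph{$\rho$-nondegenerate} if the following hold.
\begin{enumerate}
\item[(N1)] $X\ge\rho$ and $\lambda^r\ge\rho$.
\item[(N2)] Tangencies are double roots, and all other roots are simple. Distinct points among the roots, $0$ and $X$ are at least $\rho$ apart. If $0$ or $X$ is a root, it is simple and carries a vertical side. For each level $v$ and $|x|\le\frac32\lambda$,
\[
|P(x)-v|\ge\rho\min\big(1,\ \min_\zeta|x-\zeta|^{\operatorname{mult}\zeta}\big),
\]
where $\zeta$ runs over the roots of $P-v$.
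\item[(N3)] Vertical sides have length at least $\rho$. The initial and final momenta are at distance at least $\rho$ from the vertices of $\Omega^\circ$.
\item[(N4)] $\|p'\circ dF\|\ge\rho\|p'\|$ for every covector $p'$.
\item[(N5)] Suppose that the path turns twice, $\omega(h)=0$, $j\ge2$, both $\alpha$ and $\beta$ are roots, and $P$ is not exceptional. Then $|\nu(f)|\ge\rho\|f\|$ for some nonzero $f\in\PP$ divisible by $\Pi$, where
\[
\nu=\omega'(P)\,\big(1_{[\alpha,c_1]}-1_{[c_j,\beta]}\big)\,dx .
\]
\end{enumerate}
\end{definition}

Condition (N5) prevents two extremals with the same $P$, and with ranges $[\alpha,c_j]$ and $[c_1,\beta]$, from having nearly the same endpoint.

By (N1), $\|P\|\lesssim1$. The points of $J$ where $|P|=h$ are the tangencies and possibly $\alpha,\beta$. Testing against $(x-\alpha)(x-\beta)P'/(x-c_l)$, $(x-\alpha)P'$ and $(x-\beta)P'$ shows that, for sums over these points,
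\begin{equation}\label{eq:lagrange}
\max|H_i|\lesssim\Big\|\sum H_i\delta_{x_i}\Big\| .
\end{equation}

\begin{proposition}\label{prop:generic}
The endpoints of the extremals that are not $\rho$-nondegenerate have volume at most $C$ times an absolute positive power of $\rho$.
\end{proposition}

\begin{proof}
For small $t$ we discard endpoints of total volume $O(t^{1/10})$. The remaining extremals will be $t^K$-nondegenerate with $K$ absolute.

\emph{Normalization.} The endpoint is within $O(\lambda)$ of the $Y$-axis. So the cases $X<t$ and $\lambda^r<t$ cost volume $O(t)$. The same holds for (N4), by (S2). Rescale $x$ by a power of two so that $1\le|J|\le2$. The rescaled $P$ has bounded coefficients.

The momentum visits two vertices of $\Omega^\circ$. So either the oscillation of $P$ on $J$ is at least $c$, or the momentum crosses a horizontal edge of $\Omega^\circ$. In the second case $|P'|\ge c$ at a root, before rescaling. If the oscillation is small, only one level $v=\pm h$ matters. We then replace $P$ by $(P-v)/\tau$, where $\tau\ge c\lambda$ is a power of two comparable to the oscillation. There are $O(\log^2t)$ normalizations, and the normalized polynomials lie in a compact set of non-constant polynomials. It suffices to work in an arbitrarily small neighborhood of one of them, $P_0$, which we call the center.

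\emph{Coordinates.} A zero $z\in[-5,5]$ of $P_0-v$ of multiplicity $\mu$ gives a cluster of $\mu$ complex zeros of $P-v$. Subtract their mean, and take the $\mu-1$ nontrivial elementary symmetric functions of the result. If $z=0$, take the mean as well. The differentials of these functions at $P_0$ are equivalent to the $(\mu-2)$-jet at $z$, or to the $(\mu-1)$-jet if $z=0$. Since $\sum(\mu-1)\le r-2$, Hermite interpolation shows that all these differentials are independent.

Complete these functions to analytic coordinates. Then replace the symmetric functions by the centered zeros themselves, using real and imaginary parts for conjugate pairs. There are finitely many ways to do this. Now $P$ and all zeros in the clusters are analytic functions of $r$ real coordinates.

The extremal is specified by $P$, $X$, finitely many choices, and the heights of its vertical sides. A tangency imposes the equality of two real zeros, which we call twins, and adds a free height. An initial or final vertical side at a simple root imposes that this root equals $0$ or $X$, and also adds a free height. So each type of extremal is described by a bounded subset of $\R^{r+1}$.

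At most two further heights are given by (E3). They are bounded, so their gradients are $O(1/\lambda)$. Thus the endpoint map has Jacobian $O(t^{-2/r})$, and we may discard parameter sets of measure $O(t^{1/3})$.

\emph{Conditions (N2) and (N3).} For a zero $\zeta$, let $\Theta(\zeta)$ be the product of its distances to the other zeros of its cluster, omitting its twin. The differences between $\operatorname{Re}\zeta$ and the other real parts, taken once for each twin or conjugate pair, are independent linear forms in the parameters. For non-real $\zeta$ we add the form $\operatorname{Im}\zeta$. Then $\Theta(\zeta)$ is at least the product of the squares of these forms. Hence all $\Theta(\zeta)\ge t$ outside a set of measure $O(t^{1/3})$.

Let $x$ be near a cluster, and let $\zeta$ be the nearest zero. Then $|P(x)-v|\ge c\,\Theta(\zeta)|x-\zeta|^{\operatorname{mult}\zeta}$. If $\zeta$ is not real, $|x-\zeta|\ge ct$. This gives the inequality in (N2) and the separation of the roots. Each remaining condition in (N2) and (N3) excludes intervals of length $O(t)$ for one parameter: $X$, a free height, or the mean of the cluster at $0$.

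\emph{Condition (N5).} Fix the order of the real zeros. Then $\alpha$, $\beta$, the $c_l$ and the jump points of the density of $\nu$ are analytic in the coordinates. So is the functional
\[
\Phi(g)=\nu(\Pi g),\qquad \deg g\le q+1 .
\]
If $\Phi$, or one of its derivatives of order at most two, is nonzero at the center, then $\|\Phi\|\ge t$ outside a set of measure $O(t^{1/2})$. Call $[\alpha,c_1]$ and $[c_j,\beta]$ the \emph{arches}, and $[c_1,c_j]$ the \emph{gap}.

Suppose first that both arches shrink to points at the center. Then $\omega'(P)$ is a nonzero constant on each arch. Choose a monic linear $g$, with its zero in the right arch, so that this arch contributes nothing to $\Phi(g)$. We get $|\Phi(g)|\ge c\int_\alpha^{c_1}|\Pi|\ge c\,\Theta(c_1)^2$, which suffices.

In the remaining case we work at the center, and may assume that $\nu\ne0$ and $\Phi=0$ there. Then $\Pi\nu$ has at least $q+2$ sign changes. Put $R=P_0'/\Pi$, so that $\deg R\le q$. Inside an arch, the number of sign changes is at most one more than the number of distinct zeros of $R$. If both arches are nontrivial, $P_0'\nu$ is negative just outside both ends of the gap. So there is a sign change across the gap only if $R$ vanishes in it. It follows that both arches are nontrivial and that $R$ has $q$ simple zeros in $(\alpha,\beta)$, at most one of them in the gap. For $q\le1$, the nearby polynomials are therefore exceptional.

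Let $q\ge2$. Let $R_1$ be the factor of $R$ whose zeros lie in the arches; its degree is at least $q-1$. A zero of $R_1$ may be a double zero of some $P_0-v$. If it splits into two real zeros in our coordinates, the derivative of $\Phi(1)$ in the splitting is nonzero, and we are done. If it splits into a conjugate pair, $\Phi$ is analytic in the square of the imaginary part, and we use this square as a coordinate. It now suffices to find a nonzero first derivative.

Deform $P_0$ in the direction $-\psi P_0'$, where $\psi R_1$ is a polynomial of degree at most $\deg R_1+1$. To first order, each cluster away from the zeros of $R_1$ is translated with velocity $\psi$. Let $b_i$ be the jump of the density of $\nu$ at $x_i$, and put $\mathcal C(z)=\int\Pi\,d\nu/(x-z)$. Since $\Phi=0$, the derivative of $-\Phi(g)$ equals
\[
\sum_i b_i\Pi(x_i)\,(\psi g)(x_i)+\sum_l\mathcal C(c_l)\,(\psi g)(c_l)=:\int\psi g\,d\mu .
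\]
If all these derivatives vanish, the discrete measure $\mu/R_1$ annihilates the polynomials of degree at most $2q+1$. This measure is nonzero at $\alpha$, so it has at least six sign changes. We show that it has at most five.

The function $\Pi P_0'/R_1$ has constant sign on each arch. By concavity of $\omega$, the product $b_iP_0'(x_i)$ has one sign at all interior jump points of an arch, and the opposite sign at its outer end. So each arch gives at most one sign change. Next, let $g_0$ be the monic polynomial whose zeros are the sign changes of $\Pi\nu$ inside the arches. Since $\deg g_0\le q+2$,
\[
g_0(z)\,\mathcal C(z)=\int\frac{g_0\Pi\,d\nu}{x-z}.
\]
The measure $g_0\Pi\nu$ has constant sign on each arch. So on the gap the right side is monotone or of constant sign, and the gap gives at most one sign change. The two junctions give at most two more. This is the required contradiction.

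Finally, undoing the normalization changes our bounds by factors no smaller than $c\lambda^r\ge ct$.
\end{proof}

Exceptional polynomials are handled by the second variation.

\begin{lemma}\label{lem:exc}
Let $r$ exceed an absolute constant, let $\omega(h)=0$, and let $P$ be exceptional. Consider two $\rho$-nondegenerate extremals with polynomial $P$ that turn at $\alpha,c_j$ and at $c_1,\beta$ respectively. For one of them there is $t\in\ker dF$ with $|t|\lesssim1$ and $p\cdot d^2F(t,t)\gtrsim1$.
\end{lemma}

\begin{proof}
Normalize $h=1$ and $J=[-1,1]$. Then $1-P^2=(1-x^2)\Pi^2Z$ with $\deg Z=2q$. If $q=1$, let $z$ be the zero of $P'/\Pi$. We may assume $P''(z)>0$. Summing over the zeros of $P+1$,
\[
\sum(z-\zeta)^{-2}=-P''(z)/(P(z)+1)<0 .
\]
So two of these zeros, $\zeta$ and $\bar\zeta$, are not real, and they are the zeros of $Z$. The other $r-3$ lie in $J$, whence $|z-\zeta|^2\le8/(r-3)$. By symmetry assume $z\ge0$, and take the extremal that turns at $\alpha=-1$.

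On $I=[-1,-\frac12]$ we have $P=\pm\cos\theta$, with $\theta(-1)=0$ and $\theta'=(r-1)\phi/\sqrt{1-x^2}$. Here $\phi=1$ if $q=0$, and $\phi=|x-z|/|x-\zeta|\in[\frac12,2]$ if $q=1$. Thus, on the $i$-th interval of monotonicity of $P$ in $I$, for $i\ge2$,
\[
1+x\asymp i^2/r^2,\qquad |P'|\asymp\sqrt{1-P^2}\;r^2/i .
\]
The constants here and in the next two paragraphs are absolute.

A polynomial $f\in\PP$ divisible by $\Pi$ has the form $P'g$. Here $g$ is a combination of $1$, $x$ and, if $q=1$, $1/(x-z)$. Put $\|g\|=\max_I|g|$; then $|g'|\le C\|g\|$ on $I$. Let $k_i$ be the size of the jump of slope at a corner $x_i$ that is not at a turn or a tangency. Let $\varkappa>0$ be the sum, over levels $|v|<1$, of $\sqrt{1-v^2}$ times the size of the jump of $\omega'$ at $v$. The corners of the middle pass in the intervals $i\ge2$ contribute to $\sum k_i|P'(x_i)|g(x_i)^2$ at least
\[
c\varkappa r^2\sum_i\frac1i\min_{i\text{-th interval}}g^2\ \ge\ c\varkappa r^2\big(g(-1)^2\log r+\|g\|^2\big).
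\]
Indeed, the sum on the left is at least $c\|g\|^2$, and also at least $c\,g(-1)^2\log r-C\|g\|^2$.

The first interval is covered by two passes. Its corners with $\theta\le\pi/2$ have total jump at least $k_0$, the absolute value of $\omega'$ near $\pm1$. At such a corner $1+x_i\le C\sqrt{1-P(x_i)^2}/r^2$. Markov's inequality gives $|P'|\le r^2$ and $|P''|\le r^4$. So these corners contribute at least
\[
k_0|P'(-1)|\,g(-1)^2-C\varkappa\big(r^2g(-1)^2+\|g\|^2\big).
\]

For large $r$ the two estimates give, with some $c'>0$ depending on $r$ and $S$,
\[
k_0\frac{f(\alpha)^2}{|P'(\alpha)|}\le(1-c')\sum k_i\frac{f(x_i)^2}{|P'(x_i)|} .
\]
This inequality does not depend on the normalization. By duality there are numbers $t_i$ with $\sum t_i^2|P'(x_i)|/k_i\le(1-c')|P'(\alpha)|/k_0$ such that $\delta_\alpha-\sum t_i\delta_{x_i}$ is a combination of the $\delta_{c_l}$. By \eqref{eq:lagrange}, its coefficients are $\tO(1)$.

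Move the turn so as to add the mass $\tau$ to $dy$ near $\alpha$. Move each corner so as to add $-\tau t_i$ near $x_i$. Cancel the first variation of the endpoint by changing the heights at the tangencies. By \eqref{eq:calib}, the quantity $\text{length}-p\cdot\End$ changes by
\[
\frac{\tau^2}2\Big(\sum\frac{t_i^2|P'(x_i)|}{k_i}-\frac{|P'(\alpha)|}{k_0}\Big)+\tO(\tau^3).
\]
The expression in parentheses is at most $-c'|P'(\alpha)|/k_0$, which proves the lemma.
\end{proof}

\begin{definition}
A point $\xi$ is \emph{$\rho$-good} if the ball of radius $\rho$ about it lies in $X>0$, the function $d$ is $C^2$ on this ball with first and second derivatives at most $1/\rho$, and one of the following holds:
\begin{itemize}
\item the ball lies in $\mathcal F$ (then $\xi$ is called \emph{flat});
\item the ball misses $\mathcal F$, and all extremals of length at most $2$ ending in it are $\rho$-nondegenerate.
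\end{itemize}
Good points with $X<0$ are defined by reflection.
\end{definition}

\begin{corollary}\label{cor:good}
The points of $\Sigma$ that are not $\rho$-good form a semialgebraic set of bounded complexity and of area $O(\rho^{\kappa_0})$, where $\kappa_0>0$ is absolute.
\end{corollary}

\begin{proof}
A semialgebraic function has boundedly many intervals of monotonicity on each line. So, if it is bounded by $1$, its gradient exceeds $A$ only on a set of volume $O(1/A)$. Apply this to $d$, and then to its truncated derivatives. Together with Proposition~\ref{prop:generic} and (S1), this shows that the bad points of $\BB$ have volume $O(\rho^{2\kappa_0})$ for some absolute $\kappa_0>0$.

If $\xi\in\Sigma$ is not $\rho$-good, then $\dil_\lambda\xi$ is not $C\rho$-good for $\frac12\le\lambda\le1$. So the bad points of $\Sigma$ with $|\nabla d|\le A$ have area $O(A\rho^{2\kappa_0})$. By (E1), $|\nabla d|\le C(b-a)^{1-r}$. Hence the points with $|\nabla d|>A$ lie within $O(A^{-1/(r-1)})$ of the $Y$-axis, and by (S1) they have area $O(1/A)$. Take $A=\rho^{-\kappa_0}$.
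\end{proof}

\section{Two lemmas on words}\label{sec:words}

Put $I_j=(T-1)^j\LL$. This is the set of $m\in\LL$ with $m_0=\dots=m_{j-1}=0$, and $m_j\in j!\Z$ on it. If $\sa,\sbb\in S$ have independent projections, the commutator subgroup of $\langle\sa,\sbb\rangle$ has finite index in $I_1$. Choose $M_1$ so that $M_1I_1$ lies in all these subgroups. Then choose $M_0$ with $T^{M_0}\equiv1\pmod{M_1}$.

The subgroup $\Gamma^0=M_0\Z\times M_1\LL$ is normal in $\Gamma_r$. Its cosets are also additive cosets; we call them \emph{classes}. Fix a sufficiently divisible integer $M$. For each unit vector $e$ that is vertical or a vertex of $\Omega$, there are then words of length $M$ that represent elements of $\Gamma^0$ and project to $Me$. We call them \emph{blocks}. For a vertex $e$ we use the blocks $s^M$ with $\bar s=e$. \emph{The radii $n$ and $N$ below are multiples of $M$.}

\begin{lemma}\label{lem:compare}
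At distance $\delta\ge C/n$ from the $Y$-axis, the sets $\dil_{1/n}S^n$ and $\BB\cap\dil_{1/n}\Gamma_r$ differ only within distance $C/(n\delta)$ of $\Sigma$.
\end{lemma}

\begin{proof}
By \eqref{eq:boost}, the first set lies within $O(1/n)$ of $\BB$. Conversely, let $d(g)\le n$, and let the range of a shortest path to $g$ have length $R\ge cn\delta$. It suffices to write $g$ with $d(g)+O(n/R)$ letters.

By Lemma~\ref{lem:standard}, some word of length $d(g)+O(1)$ follows this path at bounded distance and has the same $X,Y$. It differs from $g$ by some $m\in I_1$ with $|m_j|\le CnR^{j-1}$. For any integer $x$ in the range, we can add $\pm\delta_x$ by inserting $O(1)$ letters.

Let $x$ be the first integer in the range, and let $0\le k_i\le R/r$. The element $(T^{k_1}-1)\cdots(T^{k_j}-1)\delta_x$ lies in $I_j$. Its $j$-th moment is $j!\,k_1\cdots k_j$, and its $l$-th moment is $O(R^l)$. Expansion in base $\lfloor R/r\rfloor$ shows that any integer of size $O(nR^{j-1})$ is a signed sum of $O(n/R)$ products $k_1\cdots k_j$. So we can remove $m_1,m_2,\dots$ in turn.
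\end{proof}

The next lemma makes exact corrections without adding letters.

\begin{lemma}\label{lem:fill}
Let $\sa,\sbb\in S$ have independent projections, with $X(\sa)\ne0$, and let $K\ge1$. For every large $R$ there are multiples $A\le R$ and $B=O_K(\log R)$ of $M$, and $z\in I_1$ with $z_j=O_K(R^j)$, such that the following holds. If $m\in M_1I_1$ and $|m_j-z_j|\le KR^j$ for all $j$, then some rearrangement of the word $\sbb^B\sa^A$ differs from it by $m$. The same statement holds for $\sa^A\sbb^B$.
\end{lemma}

\begin{proof}
For $k\ge Cl$ define the Thue--Morse words
\[
U_1=\sa^k\sbb^l,\quad U_1'=\sbb^l\sa^k,\quad U_{j+1}=U_jU_j',\quad U_{j+1}'=U_j'U_j .
\]
We have $U_{j+1}-U'_{j+1}=(1-T^{X(U_j)})(U_j-U_j')$. So $U_j-U_j'\in I_j$. Its $j$-th moment has size $\asymp lk^j$, and its $i$-th moment is $O(lk^i)$.

The same recursion, started from $gg'$ and $g'g$, gives $U_r=U_r'$ for any words $g,g'$. Thus the monoid generated by $\sa,\sbb$ satisfies the Ore condition. Hence, for any finite subset of $H=\langle\sa,\sbb\rangle$, there is a positive word $u_0$ such that $gu_0$ is represented by a positive word for every $g$ in the subset. If $g\in[H,H]$, that word is a rearrangement of $u_0$.

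Take a large constant $K'$, and powers of two $R_1<\dots<R_{r-1}$ with $R_{j+1}/R_j$ a large multiple of $\log K'$. For each $j$, consider the dyadic pairs $(k,1)$ with $C\le k\le R_j$, and $(R_j,l)$ with $l\le K'$. For each pair take $C$ copies of $U_j$ and $C$ copies of $U_j'$. Let $u$ consist of $u_0$ followed by all these words in order of increasing $k$.

By greedily exchanging $U_j$ and $U'_j$, we can reduce a $j$-th moment of size at most $K'R_j^j$ to $O(1)$. This does not affect the lower moments. For $i>j$, it changes the $i$-th moment by $O(K'(R_j\log K')^i)\le K'R_i^i/r$. So any element of $[H,H]$ with moments at most $K'R_1^j/r$ can be added to $u$, up to a bounded remainder in $[H,H]$. The bound does not depend on $u_0$, and we choose $u_0$ to absorb all such remainders.

The length of $u$ is at most $R_1(C\log K')^r$. So we can choose $K'$ large in terms of $K$, and then $R_1$ so that this length is at most $R/2$ and the required box is covered. The word $u$ has $O_K(1)$ letters $\sbb$ in each dyadic range of positions. Hence it differs from its sorted form by an element $z$ of the stated size. Pad $u$ at its two ends to make $A$ and $B$ multiples of $M$. The last claim follows by taking inverses.
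\end{proof}

\section{The structure of almost geodesic words}\label{sec:structure}

Let $\xi\in\Sigma$ be $\rho$-good and not flat. Fix a shortest standard path $\gamma$ to $\xi$, parameterized by length, and put $p=(p_0,P)=\nabla d(\xi)$. Its vertical sides at tangencies are called \emph{singular}. Let $\NN\subset G'$ be the span of the $\delta'_{c_l}$; note that $p$ vanishes on $\NN$.

For every $N$ choose $\ell^N\in\frac MN\Z^k$ with $\sum\ell_i^N=1$ and $\ell^N-\ell=O(1/N)$. Put $\xi_N=F(\ell^N)$. The \emph{offset} of $g\in\Gamma_r$ at radius $N$ is $N(\dil_{1/N}g-\xi_N)$.

\begin{definition}
For a class $\cc$, let $\TT_\cc$ be the set of all vectors
\begin{equation}\label{eq:model}
v=dF(t)+\sum_{j=1}^{n'}V(\bar s_j,\tau_j)+\tfrac12d^2F(\vartheta,\vartheta)+\int z_{s(\tau)}\delta'_{x(\tau)}\,d\tau+v_0 .
\end{equation}
Here $s_1\dots s_{n'}$ is a word of class $\cc$, $\tau_1\le\dots\le\tau_{n'}$, $t\in M\Z^k$, $n'+\sum t_i=0$, $\vartheta\in\ker dF$ and $v_0\in\NN$. The integral is over the non-singular sides, and $s(\tau)\in S$ is a step function with $\bar s(\tau)=\dot\gamma(\tau)$.
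\end{definition}

The following operation, a \emph{slide}, preserves $\TT_\cc$. Take a corner with abscissa $x_i$ and a non-vertical side adjacent to it. Remove one block from the other side of the corner. Insert it on the non-vertical side, at abscissa $x$. This adds to $v$ a fixed nonzero multiple of $\delta_x-\delta_{x_i}$.

For large $n$ put
\[
\eps=1/n,\qquad\kappa=\eps^{1/8},\qquad\eta=\eps^{1/80}.
\]
We take $\rho$ to be an absolute power of $\eps$. The exponent is so small that all the factors $\rho^{-K}$ below are at most $\eps^{-1/1000}$. In this section, $w$ is a word of length $n$ with $|\xi_w-\xi|\lesssim\eps$.

The $C^2$ bound on $d$ has two consequences.
\begin{enumerate}
\item[(A)] Count the length of $\gamma_w$ as $1$. A modification of $\gamma_w$ that moves its endpoint by $O(\sqrt\eps)$ lowers $\text{length}-p\cdot\End$ by at most $\tO(\eps)$.
\item[(B)] Let a polygon with sides of length $\gtrsim1$ end within $\rho/2$ of $\xi$. If the nonnegative function $\text{length}-d(\End)$ of the side lengths is at most $\theta\le1$ at this polygon, then its gradient there is $\tO(\sqrt\theta)$.
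\end{enumerate}

\begin{lemma}\label{lem:close}
We have $\sup|\gamma_w-\bar\gamma|\lesssim\kappa$ for some extremal $\bar\gamma$ that differs from $\gamma$ only in how the height at each tangency is divided between the passes through it.
\end{lemma}

\begin{proof}
\emph{The range.} Let $[a',b']$ be the range of $\gamma_w$. Insert a vertical segment of length $\sqrt\eps$ and apply (A). This gives $|P|\le h+\tO(\sqrt\eps)$ on $[a',b']$.

If $a'<-C\sqrt\eps$, some subpath of duration $\sqrt\eps$ passes through $a'$ and has equal abscissas at its ends. Deleting it gives $|P(a')|\ge h-\tO(\sqrt\eps)$. By (N2), $a'$ is within $\tO(\eps^{1/4})$ of a point $a^*$, which is either $0$ or a negative point of $J$ where $|P|=h$. Define $b^*$ in the same way.

\emph{Approximate extremality.} Truncate the values of $P$ to $[-h,h]$. Take a path with the same range and final abscissa as $\gamma_w$ that gives equality in \eqref{eq:calib}. Mix it into $\gamma_w$ with weight $\sqrt\eps$, using Lemma~\ref{lem:standard}. By (A), the left side of \eqref{eq:calib} for $\gamma_w$ is $\tO(\sqrt\eps)$. Hence $\gamma_w$ visits $a'$ before $b'$, and
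\[
\int\big(1-u_\pm(P)\dot x-P\dot y\big)\,d\tau\lesssim\sqrt\eps .
\]

At distance at least $\kappa$ from the roots, the integrand is $\gtrsim\kappa^2$ unless the velocity is the vertex of $\Omega$ prescribed by (E1). Within $\kappa$ of a root, it is $\gtrsim1$ unless the velocity lies on the face of $\Omega$ dual to the value of $(u_\pm(P),P)$ at that root. So all other velocities take up time $\tO(\kappa^2)$.

If $|P|<h$ at the root, this face contains no vertical vector, and the path crosses the $\kappa$-neighborhood in time $\tO(\kappa)$. If $|P|=h$, the path moves vertically there, up to an error $\tO(\kappa)$. Thus $\gamma_w$ is uniformly within $\tO(\kappa)$ of a standard path $\gamma^*$ that has range $[a^*,b^*]$, ends at abscissa $X$, and satisfies (E1) and (E2).

Suppose that $|P|=h$ at an end of this range, and move the vertical side there outwards by $\tau$. Then $\text{length}-p\cdot\End$ changes by $\tau(\omega(h)-H|P'|)+\tO(\tau^2)$. Positive $\tau$ is always allowed, and negative $\tau$ is allowed at a turn. So (E3) holds up to $\tO(\sqrt\kappa)$. Changing at most two heights by $\tO(\sqrt\kappa)$, we obtain an extremal $\gamma^{**}$ with polynomial $P$. It is $\rho$-nondegenerate, because $\xi$ is good.

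\emph{The ranges agree.} By (B) and (N4), the covector of $\gamma^{**}$ is within $\tO(\kappa^{1/4})$ of $p$. The initial and final momenta are $(p_0+m(P'),P(0))$ and $(p_0,P(X))$. So they are equally close for $\gamma$ and $\gamma^{**}$. By (N3), the two paths have the same first and last directions. Hence they turn on the same sides.

By (N2), both ranges contain all multiple roots. So a left turn is at $\alpha$ or $c_1$, and a right turn is at $c_j$ or $\beta$. By \eqref{eq:calib}, $|U(a,b)-U(a^*,b^*)|\lesssim\sqrt\kappa$. Moving a turn from a tangency out to an end of $J$ increases $U$ by an amount $\gtrsim1$. So, if the ranges differ, they are $[\alpha,c_j]$ and $[c_1,\beta]$. In that case (E3) gives $\omega(h)=0$.

The two endpoints then differ by $\pm\nu$ plus atoms at the tangencies. By (N5), $P$ is exceptional. The variation in Lemma~\ref{lem:exc} now makes $\text{length}-d(\End)$ negative for one of the two paths, which is impossible.

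So $[a^*,b^*]=[a,b]$. By \eqref{eq:lagrange}, the total heights of $\gamma^*$ and $\gamma$ at each root agree up to $\tO(\kappa)$.
\end{proof}

\begin{proposition}\label{prop:structure}
Let $w$ have class $\cc$. Its offset is within $\tO(\eta)$ of a vector of $\TT_\cc$ that lies in the same slice and has $n',|t|=O(n)$.
\end{proposition}

\begin{proof}
\emph{Stray letters.} A \emph{singular zone} is the $\eta$-neighborhood of a time interval, possibly a single instant, that $\bar\gamma$ spends at a tangency. A \emph{corner zone} is the $\eta$-neighborhood of any other corner time. In a zone, the momentum $\pi$ of $\bar\gamma$ is close to one vertex of $\Omega^\circ$. Outside the zones, by (N2) and (N3), it is at distance $\gtrsim\eta^2$ from all the vertices.

Call the letter $s_j$ \emph{regular} in two cases: if $j/n$ is in a zone and $\bar s_j$ lies on the edge dual to the corresponding vertex, or if $j/n$ is outside the zones and $\bar s_j$ is the velocity of $\bar\gamma$. The other letters are \emph{stray}; let their number be $n\mu$. The \emph{cost} of $s_j$ is $1-\langle\pi(j/n),\bar s_j\rangle\ge0$. A stray letter has cost $\gtrsim\eta^2$, and $\gtrsim1$ if it is in a zone. Integration by parts and Lemma~\ref{lem:close} bound the total cost by $\tO(n\kappa)$. Hence $\mu\lesssim\eta^8$.

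\emph{Straightening.} Delete the stray letters from $\gamma_w$. Replace each corner zone by two segments in the directions of the corner. The length is unchanged, because all these directions lie on one edge. By Green's formula, the old endpoint minus the new one is $\alpha_i(W_i+O(\eta))$. Here $\alpha_i\ge0$ is the enclosed area and $W_i=\pm\delta'_{x_i}$. We have $p\cdot W_i=-|P'(x_i)|$. Otherwise, cutting this corner of $\gamma$ would give a path of length $1$ to a point with $d>1$.

In the singular zones at a tangency $c_l$, the push-forward of $dy$ is the contribution of the adjacent non-vertical sides plus a measure of one sign. Replace this measure by one vertical side at its barycenter, on the middle pass. If the path turns at $c_l$, we also move the turn to this side. The part cut off from the two adjacent sides is then added to the measure, and the position of the side is found by the intermediate value theorem. Again the length is unchanged and the difference of endpoints is $\alpha_i(W_i+O(\eta))$, with $\alpha_i\ge0$. Now $W_i=\pm\delta''_{c_l}$ and $p\cdot W_i=-|P''(c_l)|$.

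In all cases $\alpha_i=O(\eta^2)$. The result is a polygon with the same directions as $\gamma$. Its side lengths satisfy $|\ell'-\ell|\lesssim\eta$ and $\sum\ell_i'=1-\mu$. With $V_j=V(\bar s_j,j/n)$ computed along $\bar\gamma$,
\begin{equation}\label{eq:expand}
\End(\gamma_w)=F(\ell')+\eps\sum_{\rm stray}\big(V_j+\tO(\kappa+\mu)\big)+\sum_i\alpha_i\big(W_i+O(\eta)\big).
\end{equation}
Substitute this into $d(F(\ell'))\le1-\mu$ and expand $d$ at $\xi$. We obtain
\[
\eps\sum_{\rm stray}\text{cost}+\sum\alpha_i\lesssim\eps+\Big(\mu+\sum\alpha_i\Big)^2 .
\]
The square is absorbed by the left side. So there are $\tO(\eta^{-2})$ stray letters, only $\tO(1)$ of them lie in zones, and $\alpha_i\lesssim\eps$. Moreover $|F(\ell')-\xi|\lesssim\eps\eta^{-2}$.

\emph{The side lengths.} By (B), the momentum of $p$ along the new polygon pairs with each side direction to $1+\tO(\sqrt\eps/\eta)$. So at each corner it is within $\tO(\sqrt\eps/\eta)$ of the same vertex of $\Omega^\circ$ as for $\gamma$. This determines the value of $P$ at each corner with this accuracy. Comparing the two ends of a singular side determines the value of $P'$ there. Now (N2) controls the abscissas, and \eqref{eq:lagrange} controls the heights. We get $|\ell'-\ell|\lesssim\sqrt\eps/\eta$.

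It follows that $|dF(\ell'-\ell)|\lesssim\eps\eta^{-2}$. By (N4), some $\vartheta\in\ker dF$ lies within $\tO(\sqrt\eps\,\eta^{-2})$ of $\sqrt n(\ell'-\ell)$. Therefore
\begin{equation}\label{eq:taylor}
n\big(F(\ell')-\xi_n\big)=n\,dF(\ell'-\ell^n)+\tfrac12d^2F(\vartheta,\vartheta)+\tO(\sqrt\eps\,\eta^{-3}).
\end{equation}

\emph{The vector.} In \eqref{eq:model} take the word $w$ and $t=-n\ell^n$. A letter outside the zones is given the corresponding time on $\gamma$. A letter in a zone is given the time at which $\gamma$ reaches that corner or tangency on the same pass. The vectors $V$ for $\gamma$ and $\bar\gamma$ agree modulo $\NN$, and $V$ is linear in the velocity. So, modulo $\NN$, the regular letters contribute $n\,dF(\ell')$, and the stray letters contribute $\sum V_j+\tO(\eta)$.

Read $s(\tau)$ off the regular letters outside the zones, and extend it arbitrarily. The integral in \eqref{eq:model} then reproduces the contribution of the sum in \eqref{eq:boost}, modulo $\NN$ and $\tO(\eta)$. Finally, $\tO(\eta^{-2})$ slides over distances at most $\eta$ produce $n\alpha_iW_i$, modulo $\NN$ and $\tO(\eta)$. Combining \eqref{eq:boost}, \eqref{eq:expand} and \eqref{eq:taylor} gives the estimate. The coordinates $X$ and $Y$ agree exactly.
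\end{proof}

\section{Passing to longer words}\label{sec:longer}

The next statement does not involve $n$, and holds for any small $\rho$.

\begin{proposition}\label{prop:realize}
Let $\xi\in\Sigma$ be $\rho$-good and not flat, and let $0<\sigma\le c\rho$. There is $b_\sigma\in G'$, with $|b_\sigma|\le C\sigma$, such that the following holds for every class $\cc$ and every $v\in\TT_\cc$. For all large $N$, the ball $S^N$ contains each element of $\cc$ whose offset lies in the slice of $v$, within $c\rho^2\sigma^2$ of $v+b_\sigma$.
\end{proposition}

\begin{proof}
\emph{Approximation.} The closure of $\ker dF$ in $\R^k/M\Z^k$ is a compact group. So, for each $\theta>0$, every point of $\ker dF$ is at bounded distance from some $t'\in M\Z^k$ with $|dF(t')|<\theta$. Hence there are $t^N\in M\Z^k$ with
\[
t^N=\sqrt N\vartheta+o(\sqrt N),\qquad dF(t^N)\to0 .
\]
For large $N$, the integers $\sum t_i^N=p\cdot dF(t^N)$, $X(dF(t^N))$ and $Y(dF(t^N))$ vanish.

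Spell the polygon with sides $N\ell^N+t+t^N$ in blocks, following $s(\tau)$. Insert the letters $s_j$ near the times $\tau_j$. This word has length $N$ and class $\cc$, and its offset is $v+o(1)$ modulo $\NN$.

We can shift a singular side by a bounded distance in either direction, by changing $t$. We can then move a suitable number of its blocks by a bounded distance along an adjacent side. Together these moves add any prescribed multiple of $\delta'_{c_l}$, up to $o(1)$. So we obtain the offset $v+o(1)$, in the slice of $v$.

\emph{A ball in $\TT_\cc$.} For $f\in\PP$ put $A=\max(|f(x_i)|+|f'(x_i)|)$, taken over the corners of $\gamma$. Choose $p_0'$ so that the first component of the momentum of $(p_0',f)$ vanishes at the last corner. This momentum is then $O(A)$ at every corner. So (N4) gives $A\ge c\rho\|f\|$.

At each corner make two slides, over distances $\sigma$ and $2\sigma$. Let $b_\sigma$ be their total effect. Now vary the positions $x$ of the moved blocks. This defines a map to $G'$ with bounded second derivatives. Its partial derivatives are fixed nonzero multiples of the $\delta'_x$. Apply the inequality for $A$ to $f'$ and use Taylor's formula. This gives $\max|f'(x)|\ge c\rho\sigma\|f'\|$, the maximum being over the positions of the blocks.

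By the inverse function theorem, the map covers a ball of radius $c\rho^2\sigma^2$ about $b_\sigma$, while the blocks move by at most $\sigma/2$. The approximation above is uniform over the resulting vectors of $\TT_\cc$.

\emph{Exact correction.} Choose a corner whose two directions are vertices of $\Omega$. One exists because the momentum visits two vertices of $\Omega^\circ$. Take $\sigma'\ll\rho^2\sigma^2$ so small that no $\tau_j$, and no jump of $s(\tau)$, is at a positive distance less than $2\sigma'$ from this corner time.

Move $O(\log N)$ blocks past boundedly many letters at the corner. This changes the offset by $o(1)$. Our words now contain one of the subwords of Lemma~\ref{lem:fill}, with $K=1$ and $R=\sigma'N$. Rearranging it can add any element of $M_1I_1$ whose effect on the offset lies in a certain ball. The radius of this ball does not depend on $N$. Its center $z'=O(\sigma')$ is the same for all our words, up to $o(1)$.

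Let $g\in\cc$ have its offset in the ball about $v+b_\sigma$ of half the radius found above. Approximate this offset minus $z'$, and then rearrange. We obtain $g$ exactly.
\end{proof}

Now let $\xi$ be a flat good point. Its projection lies inside an edge $[\bar\sa,\bar\sbb]$ of $\Omega$, where $\sa,\sbb\in S$ and $X(\sa)\ne0$. Choose $\xi_N=\xi+O(1/N)$ with projection $(A_N\bar\sa+B_N\bar\sbb)/N$, where $A_N$ and $B_N$ are multiples of $M$ with sum $N$. Define offsets as before.

\begin{corollary}\label{cor:transfer}
Let $n,\rho,\eta$ be as in \S\ref{sec:structure}, and put $\sigma=\eta^{1/3}$. For each $\rho$-good $\xi\in\Sigma$ there is $b\in G'$, $|b|\le C\sigma$, with the following property. Let an element of $S^n$ have offset $v=\tO(1)$. Then, for large $N$, the ball $S^N$ contains every element of the same class whose offset lies in the slice of $v$, within $\eta$ of $v+b$.
\end{corollary}

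\begin{proof}
If $\xi$ is not flat, combine Propositions~\ref{prop:structure} and~\ref{prop:realize}.

If $\xi$ is flat, take $b=0$. Let $w$ be the given word and $g$ the target. Apply Lemma~\ref{lem:fill} with $R=\sigma'N$, where $\sigma'\ll\rho$. After rescaling, the point $(w\,\sbb^B\sa^A)^{-1}(g-T^{X(w)}z)$ lies in the $\rho$-ball about $\xi$. So it is the endpoint of a flat path with boundedly many sides.

Follow this path at bounded distance by a word $w'$ in $\sa^M$ and $\sbb^M$ with the same $X,Y$. The word $w\,\sbb^B\sa^Aw'$ has length $N$ and the class of $g$. Its $j$-th moment differs from that of $g-T^{X(w)}z$ by $O(N^j)$, with a constant independent of $K$. So, for $K$ large, a rearrangement of $\sbb^B\sa^A$ gives $g$.
\end{proof}

\section{An explicit family of geodesics with one extra switch}\label{sec:family}

At a good non-flat point, every $\TT_\cc$ is invariant under the group
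\[
\Lambda=dF\Big(\Big\{t\in M\Z^k:\sum t_i=0\Big\}\Big)+\NN .
\]
This group is cocompact in $\ker p$. Let $v_*$ be the vector \eqref{eq:model} with the empty word, with $t$, $\vartheta$ and $v_0$ all zero, and with $s(\tau)$ chosen to maximize $z_sP'(x(\tau))$ at each time.

\begin{proposition}\label{prop:family}
Let $r$ be odd. There are $\rho_0>0$ and a set $\Sigma_*\subset\Sigma$ of positive area, consisting of $\rho_0$-good non-flat points, at which the following hold with uniform constants.
\begin{enumerate}
\item[(a)] The closure of $\Lambda\cap G'$ contains a linear subspace of codimension at most $3$ in $G'$.
\item[(b)] The codimension of $\NN$ in $G'$ is at least $(r-3)/2$.
\item[(c)] Let $0<\theta<1$. Consider the vectors \eqref{eq:model} in a given ball of bounded radius that satisfy $n',|t|=O(n)$ and $p\cdot v\ge p\cdot v_*-\theta$. They lie within $O(\sqrt\theta)$ of $O(n)$ cosets of $\NN$.
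\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The family.} Count $\pm h$ among the breakpoints of $u_+$. If $\omega(h)>0$, put $v_1=h$. Otherwise let $v_1$ be an interior breakpoint. In both cases $\omega(v_1)>0$. Let $v_2$ be an adjacent breakpoint.

Take $P$ of degree $r-1$ with all zeros of $P-v_1$ in $(0,X)$. They are simple if $v_1<h$. They are double, with $P\le h$, if $v_1=h$. Make one gap between consecutive zeros much longer than the others, and put $0$ and $X$ close to the extreme zeros. Then one excursion of $P$ from $v_1$ dominates all the others.

Scale $P-v_1$ so that this excursion slightly overshoots $v_2$ if $|v_2|<h$, and touches $v_2$ if $|v_2|=h$. The other excursions reach no breakpoint. Let $\gamma$ be the extremal with range $[0,X]$. Give it arbitrary positive heights at the double zeros of $P-v_1$, and a small positive height at a touching point with $v_2$. These paths depend on $r+1$ parameters.

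Any path with the same endpoint has length at least $L_0=u_+(v_1)X+v_1Y$. If it leaves the strip $-\delta\le x\le X+\delta$, its length is at least $L_0+\delta\omega(v_1)$. Fix $\delta$ so that $|P|\le h$ on this strip. The length of $\gamma$ tends to $L_0$ as the overshoot, or the small height, tends to zero. So shortest paths stay in the strip, and \eqref{eq:calib} shows that $\gamma$ is shortest.

Another member of the family with the same endpoint gives equality in \eqref{eq:calib} for $P$. So it has the same corners, and then the same heights. Thus the endpoints form a dilation-invariant semialgebraic set with nonempty interior. For small $\rho_0$, its $\rho_0$-good points on $\Sigma$ have positive area. By (N4), the covector of $\gamma$ at such a point is $\nabla d$.

Let $x_1,\dots,x_m$ be the distinct abscissas of the corners. If tangencies are counted twice, there are $r+1$ of them. Hence $m\ge(r+1)/2$, and $\NN$ has codimension $m-2$ in $G'$. This proves (b).

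A variation $t$ changes $X$ by some $n_0$, and adds masses $n_i$ to $dy$ at the $x_i$. The map $t\mapsto(n_0,\dots,n_m)$ is rational and surjective, and it determines $dF(t)$ modulo $\NN$. The induced map $\R^{m+1}\to G/\NN$ is onto, so its kernel is a line. This line is spanned by $(0,\varpi)$, where $\varpi_i$ is the residue at $x_i$ of $\prod_l(x-x_l)^{-\operatorname{mult}x_l}$. Indeed, the residue theorem gives
\begin{equation}\label{eq:residue}
\sum\varpi_i\delta_{x_i}+\sum_{\rm tangencies}\varpi_i'\delta'_{x_i}=0\quad\text{on }\PP ,
\end{equation}
and at each $x_i$ the coefficient of the highest derivative is nonzero.

\emph{Proof of (a).} Differentiate \eqref{eq:residue} along a motion of the $x_i$ with $\dot\varpi=0$. The result is a relation among $r+1$ Hermite functionals of $f'$, and $f'$ ranges over a space of dimension $r-1$. Such relations form a plane. The highest coefficients of the relation determine all the $\dot x_i$. So these motions form a space of dimension at most $2$.

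At least $m-2$ of the $x_i$ vary freely in our family. Hence the map to $\varpi$ has rank at least $m-4$. For almost all parameters, therefore, $\varpi$ lies in no rational subspace of dimension less than $m-4$. Let $\Sigma_*$ be the set of good points with this property.

Modulo $\NN$, the group $\Lambda\cap G'$ contains the image of a full lattice in the rational subspace
\[
n_0=\sum_{i\ge1}n_i=\sum_{i\ge1}n_iP(x_i)=0 .
\]
This subspace contains $\varpi$. By Kronecker's theorem, the closure of the lattice plus $\R\varpi$ contains the smallest rational subspace through $\varpi$. Its image in $G'/\NN$ has dimension at least $m-5$. This proves (a).

\emph{Proof of (c).} Since $n'+\sum t_i=0$, the difference $p\cdot(v_*-v)$ is the sum of three nonnegative terms:
\[
\sum_j\big(1-p\cdot V(\bar s_j,\tau_j)\big),\qquad-\tfrac12p\cdot d^2F(\vartheta,\vartheta),\qquad\int\big(z_{s_*(\tau)}-z_{s(\tau)}\big)P'(x)\,d\tau .
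\]
Here $s_*$ is the step function that defines $v_*$.

By \eqref{eq:calib}, the second term is at least $c$ times the sum of the squared displacements of the $x_i$. These displacements determine $\vartheta\in\ker dF$, by \eqref{eq:lagrange}. So $|\vartheta|^2=O(\theta)$. The zeros of $P'$ are simple, so the third term shows that $z_{s(\tau)}\ne z_{s_*(\tau)}$ only for a time $O(\sqrt\theta)$.

If a summand of the first term is small, there are two possibilities. Either $\bar s_j=\dot\gamma(\tau_j)$, or $x(\tau_j)$ is near some $x_i$ and $\bar s_j$ lies on the corresponding edge of $\Omega$. In the second case, with $\bar s_j\ne\dot\gamma(\tau_j)$, the summand is at least $c|x(\tau_j)-x_i|^{\operatorname{mult}x_i}$. Moving the letter to $x_i$ changes $V$ modulo $\NN$ by at most a multiple of the same quantity. At $x_i$, the vector $V$ is a combination of the columns of $dF$ with bounded coefficients in $\frac1M\Z$.

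Hence $v\equiv v_*+dF(t')+O(\sqrt\theta)$ modulo $\NN$, with $t'\in\frac1M\Z^k$ and $|t'|=O(n)$. The corresponding points $(n_0,\dots,n_m)$ lie in a fixed lattice, have size $O(n)$, and are at bounded distance from a line. There are $O(n)$ such points.
\end{proof}

\section{Counting the elements of a ball}\label{sec:count}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Put $A_0=\vol\BB$ and $E(N)=|S^N|N^{1-D}-A_0N$. We show that $E$ is bounded and that, for large $n$,
\begin{equation}\label{eq:key}
\liminf_{N\to\infty}E(N)\ \ge\ E(n)+c\,n^{-48/r}-C\,n^{-\kappa_1},
\end{equation}
where $\kappa_1>0$ is absolute. For $r>48/\kappa_1$ this implies that $E(N)$ converges to some $A_1$, and that $A_1-E(n)\ge c\,n^{-48/r}$ for large $n$. This is the theorem.

Fix a large $n$, with $\rho,\eta,\sigma$ as in Corollary~\ref{cor:transfer}. Let $L\asymp\rho^{-\kappa_0/2}$ be a multiple of $r!$.

\emph{Localization.} Let $\chi$ be the probability density proportional to $\prod_i\max(0,1-|v_i|/L)$, in the coordinates $X,m_j$. For $N\ge n$, the lattice $N\dil_{1/N}\Gamma_r$ contains $r!\Z^{r+1}$. Let $\mu_N$ give each point of $N\dil_{1/N}S^N$ a mass equal to the covolume of this lattice. Put
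\[
\Delta_N=\chi*\big(\mu_N-\vol|_{N\BB}\big),\qquad\text{so that}\qquad E(N)=N^{-r}\int\Delta_N .
\]
The translates of $\chi$ by $L\Z^{r+1}$ have constant sum. Hence $|\Delta_N|\le1$. By Lemma~\ref{lem:compare}, at distance $\delta\ge CL/N$ from the $Y$-axis, the function $\Delta_N(N\,\cdot\,)$ vanishes outside the $C(L+1/\delta)/N$-neighborhood of $\Sigma$.

By (S1), each dyadic range of $\delta$ contributes $O(\delta^{r-1}(L+1/\delta))$ to $E(N)$. The region $\delta<CL/N$ contributes $O(L^rN^{1-r})$. So $E(N)$ is bounded, and the region $\delta\le2L^{-1/2}$ contributes $O(1/L)$. By Corollary~\ref{cor:good} and (S1), the $CL/N$-neighborhood of the bad points contributes $O(L\rho^{\kappa_0})$.

Let $\Sigma'$ be the set of good points at distance at least $L^{-1/2}$ from the $Y$-axis. Near these points $\Sigma$ has curvature $\tO(1)$. Let $\mathbf n$ be the outer unit normal. Tubular coordinates give
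\begin{equation}\label{eq:local}
E(N)=\int_{\Sigma'}\theta_N(\xi)\,d\xi+O(1/L),\qquad\theta_N(\xi)=\int_{-CL}^{CL}\Delta_N(N\xi+s\mathbf n)\,ds .
\end{equation}

Fix $\xi\in\Sigma'$. Let $\mu_N^\xi$ be $\mu_N$ translated by $-N\xi$, and let $\mathcal H$ be Lebesgue measure on the half-space $\mathbf n\cdot v\le0$. Put $\varphi(v)=\int_{-CL}^{CL}\chi(s\mathbf n-v)\,ds\ge0$. Then
\[
\theta_N(\xi)=\int\varphi\,d(\mu_N^\xi-\mathcal H)+\tO(1/N).
\]

\emph{Translations.} By Lemma~\ref{lem:compare}, $\mu_n^\xi-\mathcal H$ has mass zero on each cell of $r!\Z^{r+1}$ within distance $O(L)$ of the origin, except in a layer of thickness $O(\sqrt L)$. The cells of mass zero contribute $O(L^{-2})$ to $\nabla\chi*(\mu_n^\xi-\mathcal H)$, since this is the sum of the oscillations of $\nabla\chi$ over the cells. The layer contributes $O(L^{-3/2})$. Also, translating $\mathcal H$ by a bounded vector $\tau$ changes $\int\varphi\,d\mathcal H$ by $\mathbf n\cdot\tau$. So, for $\tau=O(1)$,
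\begin{equation}\label{eq:shift}
\int\varphi(v+\tau)\,d\mu_n^\xi=\int\varphi\,d\mu_n^\xi+\mathbf n\cdot\tau+O(L^{-1/2}).
\end{equation}

\emph{Comparison of two radii.} At radius $n$, the offsets of one class in one slice form a coset of a lattice. This lattice has a fundamental parallelepiped of diameter $O(1/n)$. Attach such a cell to each element of $S^n$ with offset $O(L)$, and translate it by the vector $b$ of Corollary~\ref{cor:transfer}. The translated cells of one class are disjoint. For large $N$, every element of that class with offset in these cells belongs to $S^N$. The $\mu_N$-mass of these elements in one cell tends to the $\mu_n$-mass of one point. Hence
\begin{equation}\label{eq:monotone}
\int\varphi\,d\mu_N^\xi\ge\int\varphi(v+\tau_N)\,d\mu_n^\xi-O(1/n)-o(1),\qquad\tau_N=N(\xi_N-\xi)-n(\xi_n-\xi)+b .
\end{equation}
By the choice of $\xi_n$ and $\xi_N$, we have $\tau_N=O(1)$ and $\mathbf n\cdot\tau_N=O(\sigma)$. Together with \eqref{eq:shift}, this gives
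\begin{equation}\label{eq:pointwise}
\liminf_{N\to\infty}\theta_N(\xi)\ge\theta_n(\xi)-O(\sigma+L^{-1/2})\qquad(\xi\in\Sigma').
\end{equation}

\emph{The additional elements.} Let $\xi\in\Sigma_*$; for large $n$ this set lies in $\Sigma'$. Put $\sigma_*=n^{-8/r}$, which is much larger than $\sigma$ when $r$ is large. Apply Proposition~\ref{prop:realize}, with $\rho_0$ and $\sigma_*$, to the vectors of $v_*+\Lambda$. Let $\mathcal X$ be the $c\sigma_*^2$-neighborhood of $v_*+b_{\sigma_*}+\Lambda$, taken inside the slices. For large $N$, the ball $S^N$ contains all elements of $\Gamma^0$ whose offsets have size $O(L)$ and lie in $\mathcal X$. Only finitely many vectors of $\Lambda$ are needed for this.

Choose $cL^r$ disjoint unit balls, centered at points of $v_*+b_{\sigma_*}+\Lambda$ within $cL$ of the origin. On these balls, and on their bounded translates, $\varphi\ge cL^{-r}$. By Proposition~\ref{prop:family}(a), $\mathcal X$ has measure at least $c\sigma_*^6$ in the central slice of each ball.

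On $\mathcal X$ we have $p\cdot v\ge p\cdot v_*-C\sigma_*$. So Propositions~\ref{prop:structure} and~\ref{prop:family}(b),(c) apply to the translated cells that meet $\mathcal X$. In each of these central slices, such cells have total measure
\[
O\big(n\,\sigma_*^{(r-3)/4}\big)=O\big(n^{-1+6/r}\big)=o(\sigma_*^6).
\]
The rest of $\mathcal X$ was not counted in \eqref{eq:monotone}. It adds at least $c\sigma_*^6=c\,n^{-48/r}$ to the right side of \eqref{eq:pointwise}, for every $\xi\in\Sigma_*$.

Finally, $|\theta_N|\le CL$, so Fatou's lemma applies in \eqref{eq:local}. Both $\sigma$ and $1/L$ are comparable to absolute positive powers of $1/n$. This proves \eqref{eq:key}.
\end{proof}

\section{Conclusion}

For the groups $\Gamma_r$ of Theorem~\ref{thm:main}, every limit metric is semialgebraic, and any two points are joined by a shortest path with boundedly many switches. Even so, no generating set has a rational growth series. The obstruction is the integrality of the switching times, and chattering plays no part in it.

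We have not tried to make $r_0$ small. The argument needs the exponent $48/r$ to be smaller than an absolute constant, so it does not decide the case of the Engel group $\Gamma_3$. Nor does it apply to the step-five lattice of \cite{LZ}, where chattering rules out an analogue of Lemma~\ref{lem:standard}. It would be interesting to know whether either group has a generating set with rational growth, and whether every nilpotent group of class two has one.

\end{document}
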